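\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,tikz}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\oH}{\overline H}
\newcommand{\oC}{\overline C}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{From Brauer algebras to Kauffman homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
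We categorify the two-variable Kauffman polynomial, which is the Markov trace on the Birman--Murakami--Wenzl deformation of the Brauer algebra. Brauer diagrams are realized as graded matrix factorizations, and a crossing as a filtration on the Brauer diagram of a transposition. We prove that the resulting complexes satisfy all Reidemeister relations, as conjectured by Khovanov and Rozansky. This gives a link homology for each Lie algebra $\mathfrak{so}(2N+2)$. We then show that the reduced homologies stabilize, as $N$ grows, to a finite dimensional triply graded invariant, whose existence was conjectured by Gukov and Walcher. For knots its dimension is at least that of HOMFLY-PT homology. In particular it detects the unknot.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All vector spaces are complex. A \emph{Brauer diagram} is a perfect matching of $2d$ points, of which $d$ lie at the bottom and $d$ at the top of a rectangle. Stacking diagrams, and replacing each closed loop by a scalar $\delta$, defines the \emph{Brauer algebra} $\mathrm{Br}_d(\delta)$ of \cite{Bra37}. If overcrossings are distinguished from undercrossings, one obtains its deformation, the \emph{BMW algebra} \cite{BW89,Mur87}.

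To fix conventions, number the ends of a crossing $\sigma$ clockwise by $1,2,3,4$, starting at an end of the upper strand. Let $\bar\sigma$ be the opposite crossing, and let $K_j$ be the matching of the four ends which joins $1$ to $j$. The BMW algebra is spanned by tangle diagrams, modulo the second and third Reidemeister moves and the relations
\begin{equation}\label{skein}
\begin{gathered}
\sigma-\bar\sigma=(q-q^{-1})(K_2-K_4),\qquad
\text{circle}=\delta=1+\frac{a-a^{-1}}{q-q^{-1}},\\
\text{positive curl}=-a^{-1},\qquad \text{negative curl}=-a .
\end{gathered}
\end{equation}
They evaluate a diagram $D$ of an oriented link $L$ to a scalar $\langle D\rangle$. If $w$ is the writhe of $D$, then $F_L(a,q)=(-a)^w\langle D\rangle/\delta$ is the \emph{Kauffman polynomial} \cite{Kau90}.

Ehrig and Stroppel \cite{ES16} found a hidden grading on $\mathrm{Br}_d(\delta)$, which explains the variable in the Kazhdan--Lusztig polynomials governing its modules. Such gradings are now known for all cyclotomic Brauer algebras in characteristic different from $2$, see \cite{GRS26,BSW26}. One categorical level higher, the variables in \eqref{skein} call for an explanation of the same kind. Can Brauer diagrams be replaced by graded objects, so that $q$ becomes a grading shift and tangles become complexes? And are $a$ and $q$ two gradings on a single link homology?

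For the Hecke algebra and the HOMFLY-PT polynomial, Khovanov and Rozansky answered both questions \cite{KR08a,KR08b}. For the Kauffman polynomial, Gukov and Walcher \cite{GW05} conjectured that a triply graded homology exists, and proposed the potential $xy^2+x^{2N+1}$ for the specialization $a=q^{2N+1}$. Khovanov and Rozansky \cite{KR07} built from this potential a complex $C_N(D)$. They proved its invariance under the first two Reidemeister moves and conjectured invariance under the third. Our first result settles this conjecture.

\begin{mainthm}\label{A}
Let $N\geq1$. Up to homotopy equivalence, the complex $C_N(T)$ of a tangle diagram $T$ is invariant under the second and third Reidemeister moves, and under the first one up to a shift. The classes of these complexes satisfy \eqref{skein} with $a=q^{2N+1}$. In particular, they define a bigraded link homology with Euler characteristic $\delta F_L(q^{2N+1},q)$.
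\end{mainthm}

There is a reduced version $\oH_N(L)$ of this homology, defined for oriented links with a distinguished component. It is one-dimensional for the unknot. We record homological degrees by a variable $t$. The main result is the following.

\begin{mainthm}\label{B}
Let $L$ be an oriented link with $\ell$ components, one of which is distinguished. There is a finite dimensional triply graded vector space $\cH(L)$, whose isomorphism class is an invariant of $L$, with the following properties.
\begin{enumerate}[{\rm 1.)}]
\item Its Poincar\'e polynomial $P_L(a,q,t)$ satisfies
\[P_L(a,q,-1)=(q^{-1}-q)^{\ell-1}F_L(a,q).\]
\item For all large $N$, the Poincar\'e polynomial of $\oH_N(L)$ is $P_L(q^{2N+1},q,t)$.
\item For every $N\geq1$ there is a spectral sequence starting at $\cH(L)$, with $k$th differential of degree $a^{-2k}q^{2k(2N+1)}t$, whose limit becomes $\oH_N(L)$ on setting $a=q^{2N+1}$.
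\item If $L$ is a knot, then $\dim\cH(L)$ is at least the dimension of its reduced HOMFLY-PT homology. In particular, $\dim\cH(L)=1$ only for the unknot.
\end{enumerate}
\end{mainthm}

For instance, the homology of the trefoil has dimension nine, and its gradings are those predicted in \cite{GW05}; see Section~\ref{sec:example}.

The difficulty in Theorem~\ref{A} lies in a graph with three vertices forming a triangle, which occurs on either side of the third Reidemeister move. We avoid decomposing it. Instead we regard a crossing as the Brauer diagram $K_3$ together with a filtration. The two sides of the move are then two filtrations on one object, because the braid relation holds for Brauer diagrams. The obstructions to making the identity a filtered map are homology groups of small closed diagrams. They vanish because of parity and the first two moves.

For Theorem~\ref{B} we do not construct a theory at $N=\infty$. Invariance gives a bound on $\oH_N(L)$ which is uniform in $N$. A deformation of the potential shows that $\oH_N(L)$ can only grow with $N$, and it retains enough of the grading to compare degrees.

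Several ingredients come from earlier work. The description of a vertex as a convolution of saddle morphisms, and the role of the virtual crossing $K_3$, are due to \cite{KR07}. The invariance under the first two moves is proved there as well. We include short proofs, since we need their by-products. The graph relations which appear lift those of Kauffman and Vogel \cite{KV92}. Deforming the potential is an idea of Gornik \cite{Gor04}, and parts 2.) and 3.) of Theorem~\ref{B} are modelled on Rasmussen's results \cite{Ras15} in type A, where the triply graded theory was known beforehand.

By different methods, Webster \cite{Web17} constructed a bigraded link homology for each simple Lie algebra separately. We do not compare his $\mathfrak{so}(2N+2)$ homology with the present one. Nor do we treat the further differentials which \cite{GW05} predicts for odd orthogonal and symplectic Lie algebras. Our proof of 2.) gives no explicit bound on $N$.

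\section{Brauer diagrams and matrix factorizations}\label{sec:mf}

Fix $N\geq 1$ and put $\nu=2N+1$. Let $z=(x,y)$ be a pair of variables with $\deg x=2$ and $\deg y=2N$, and set
\[
W(z)=xy^2+x^{\nu},\qquad J=\C[x,y]/(xy,\;y^2+\nu x^{2N}).
\]
Then $W(-z)=-W(z)$, and the Jacobi algebra $J$ has the basis $1,x,\dots,x^{2N},y$. We write $[n]=(q^n-q^{-n})/(q-q^{-1})$, and from now on $\delta=[\nu]+1$. Thus $\dim_qJ=q^{2N}\delta$.

\subsection{Matrix factorizations}
Let $R_k=\C[z_1,\dots,z_k]$. A \emph{factorization with $k$ ends} is a graded free $R_k$-module $M$, bounded below, with an endomorphism $d$ of degree $\nu$ such that $d^2=\sum_iW(z_i)$. Signs in tensor products and Hom complexes are governed by the parity of the degree. The shift $M\{j\}$ raises degrees by $j$. For a Laurent polynomial $f(q)$ with nonnegative coefficients, $fM$ is the corresponding sum of shifts. We call a graded space \emph{even} or \emph{odd} if all its degrees are.

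Let $\Hom^*(M,M')$ be the homology of the graded Hom complex. Its part of degree zero is the space of morphisms in the homotopy category. Let $\cT_k$ be the full subcategory of objects homotopy equivalent to one of finite rank. It is a triangulated Krull--Schmidt category with finite dimensional spaces $\Hom^*$, and
\[M[1]\cong M\{-\nu\}.\]
Since $\nu$ is odd, suspension changes parity. We use the following standard facts.

\begin{enumerate}[(F1)]
\item \emph{Stabilization} \cite{Buc21}. A finitely generated graded $R_k$-module killed by $\sum_i W(z_i)$ has a stabilization in $\cT_k$. This is functorial, and short exact sequences give triangles. The quotient by a regular sequence stabilizes to a Koszul factorization on that sequence.
\item \emph{Gluing} \cite{KR08a,DM13}. The categories $\cT_k$ are preserved by tensor products and by joining two ends. The latter means imposing $z_i=-z_j$ and forgetting the action of these variables. A network with no free ends has finite dimensional homology, on which the variables of each edge act through $J$.
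\item \emph{Duality} \cite{Buc21,Mur13,CM16}. In $\cT_k$, the space $\Hom^j(M,M')$ is naturally dual to $\Hom^{2Nk-j}(M',M)$. For $M$ of finite rank, let $M^\vee$ be its dual over $R_k$, with each $z_i$ replaced by $-z_i$. If $M$ is glued from pieces $M_i$ of finite rank, then $\Hom^*(M,M')$ is the homology of the closed network formed by $M'$ and the $M_i^\vee$, naturally in $M'$ and up to an even shift.
\end{enumerate}

\begin{lemma}\label{split}
A morphism $f\colon P\to Q$ in $\cT_k$ is split injective if $\Hom^*(P,f)$ is injective, and split surjective if $\Hom^*(Q,f)$ is surjective.
\end{lemma}
\begin{proof}
In the first case the dual map $\Hom^*(Q,P)\to\End^*(P)$ is surjective by (F3). In both cases take a preimage of the identity.
\end{proof}

\subsection{Brauer diagrams}\label{sec:brauer}
For a matching $m$ of $2d$ ends, let $K_m$ be the stabilization of
\[R_{2d}/(z_i+z_j\mid \{i,j\}\in m).\]
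It is a tensor product of $d$ copies of the \emph{arc} $K\in\cT_2$. Gluing an arc to an end does not change a factorization. Closing an arc gives the Koszul complex on the two derivatives of $W$. Its homology is $J\{-2N\}$, of graded dimension $\delta$. Hence the $K_m$ compose like Brauer diagrams with loop value $\delta$. Moreover $K^\vee\cong K\{2N\}$. If $m$ and $m'$ together form $l$ loops, it follows that
\begin{equation}\label{homK}
\Hom^*(K_m,K_{m'})\cong J^{\otimes l}\{2N(d-l)\}.
\end{equation}
This is an even, cyclic $R_{2d}$-module.

\subsection{Filtered factorizations}
A \emph{filtered factorization} is a factorization with a finite decomposition $M=\bigoplus_iM_i$ into free modules, such that $d$ preserves $F^i=\bigoplus_{j\geq i}M_j$ and each $M_i=F^i/F^{i+1}$ lies in $\cT_k$. The components $M_i\to M_{i+1}$ of $d$ turn the objects $X^i=M_i[i]$ into a complex $X$ over the additive category $\cT_k$. We call it the \emph{complex of $M$}, and view it in the homotopy category $K^b(\cT_k)$. Its formation commutes with gluing. We write $X\langle1\rangle$ for $X$ moved up by one homological degree.

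For complexes $X,X'$ let $H^i(X,X')$ be the $i$th cohomology of the complex of graded spaces $\Hom^*(X,X')$. If $X$ and $X'$ are the complexes of $M$ and $M'$, then the filtration on $\Hom_{R_k}(M,M')$ gives a spectral sequence of $R_k$-modules
\begin{equation}\label{ss}
E_2^i=H^i(X,X')\{i\nu\}\ \Longrightarrow\ \Hom^*(M,M').
\end{equation}
The next lemma is our tool for the third Reidemeister move.

\begin{lemma}\label{rigid}
Let $M,M'$ be filtered factorizations which are isomorphic in $\cT_k$, and let $X,X'$ be their complexes. Assume for all $X_1,X_2\in\{X,X'\}$ that $H^{i}(X_1,X_2)=0$ for $i\leq-2$ and that $H^{-1}(X_1,X_2)$ is even. Then $X\cong X'$ in $K^b(\cT_k)$.
\end{lemma}
\begin{proof}
In any of the four Hom complexes, decompose maps as $f=\sum f_i$ and the differential as $\partial=\partial_0+\partial_1+\cdots$, according to the change of the filtration index. Suppose that $f\in F^i$ and $\partial f\in F^{i+2}$. Then $f_i$ defines a class in $E_2^i$. If this class vanishes, then $f_i=\partial_1g_{i-1}+\partial_0g_i$ with $\partial_0g_{i-1}=0$, and so $f-\partial(g_{i-1}+g_i)\in F^{i+1}$.

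By assumption $E_2^i=0$ for $i\leq-2$, and $E_2^{-1}$ vanishes in degree zero because $\nu$ is odd. Hence mutually inverse homotopy equivalences $f\colon M\to M'$ and $g\colon M'\to M$ can be chosen in $F^0$. Their components $f_0$ and $g_0$ are chain maps between $X$ and $X'$. Write $gf-1=\partial h$. By the same argument we can choose $h\in F^{-1}$. Then $\partial_0h_{-1}=0$ and $g_0f_0-1=\partial_1h_{-1}+\partial_0h_0$. This says that $g_0f_0=1$ in $K^b(\cT_k)$. In the same way $f_0g_0=1$.
\end{proof}

If $M$ has only the steps $-1,0,1$, put $Y=M/F^1$. There are triangles
\begin{equation}\label{tri}
X^1[-1]\to M\to Y\to X^1,\qquad X^{-1}\to X^0\to Y\to X^{-1}[1],
\end{equation}
and the differential $X^0\to X^1$ is the composite through $Y$.

\begin{lemma}\label{unique}
In this situation, assume that there is no nonzero morphism $M_1\to M_{-1}[-1]$. Then $X$ is determined up to isomorphism by the diagram $M_1\to M\to M_{-1}$ in the homotopy category.
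\end{lemma}
\begin{proof}
The second map determines the triangle $M_{-1}[-1]\to F^0\to M\to M_{-1}$. By assumption, the first map has only one lift $M_1\to F^0$. This determines the triangle $M_1\to F^0\to M_0\to M_1[1]$. The differentials of $X$ are $M_{-1}[-1]\to F^0\to M_0$ and $M_0\to M_1[1]$.
\end{proof}

\section{Crossings as filtered Brauer diagrams}\label{sec:crossing}

Consider four ends in cyclic order. For $j=2,3,4$ put $u_j=x_1+x_j$ and $v_j=y_1+y_j$, and write $K_j$ for the factorization of the matching which joins $1$ to $j$. Let $S=\C[u_j,v_j\mid j=2,3,4]$. Then $R_4=S[\sum x_i,\sum y_i]$, and we also regard $S$ as the quotient $R_4/(\sum z_i)$. In this quotient $\sum x_i^\nu$ vanishes whenever some $u_j$ does. Hence
\[
\sum x_i^\nu=h\,u_2u_3u_4,\qquad \sum x_iy_i^2=u_2v_3v_4+v_2u_3v_4+v_2v_3u_4
\]
for a polynomial $h$ in $u_2,u_3,u_4$. The second formula is a direct expansion.

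Let $A=S[\theta]/(\theta^2-h)$, where $\deg\theta=2N-2$. Write $r\in A$ as $r=\re r+\theta\im r$ with $\re r,\im r\in S$, and put
\[
\bar r=\re r-\theta\im r,\qquad I(r)=(\re r,\im r)=\im(rA)\subset S,\qquad \alpha_j=v_j+\theta u_j.
\]
The two formulas above combine to
\begin{equation}\label{pot}
\sum W(z_i)=\im(\alpha_2\alpha_3\alpha_4)\quad\text{in }S.
\end{equation}
Therefore the potential kills the module $O=S/I(\alpha_2\alpha_4)$.

\begin{lemma}\label{filtration}
Let $O^1\subset O^0\subset O$ be the submodules generated by $\alpha_4\bar\alpha_4$ and by $I(\alpha_4)$. Then
\[
O/O^0=S/I(\alpha_4),\qquad O^0/O^1\cong A/(\alpha_2,\bar\alpha_4)\{2\},\qquad O^1\cong S/I(\alpha_2)\{4N\}.
\]
\end{lemma}
\begin{proof}
The $S$-linear map $A\to I(\alpha_4)$, $r\mapsto\im(r\alpha_4)$, sends $1$ to $u_4$ and $\theta$ to $v_4$. So it is surjective with kernel $S\bar\alpha_4$. It maps $\alpha_2A$ onto $I(\alpha_2\alpha_4)$ and $\bar\alpha_4A$ onto $S\alpha_4\bar\alpha_4$. This gives the second isomorphism. For the third, note that
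\[\alpha_4\bar\alpha_4\,I(\alpha_2)\subset I(\alpha_2\alpha_4)\subset I(\alpha_2),\]
and that $\alpha_4\bar\alpha_4=v_4^2-hu_4^2$ is not a zero divisor modulo $I(\alpha_2)=(u_2,v_2)$.
\end{proof}

To describe the stabilizations, define for $f,g\in A$ a factorization $\mathsf K(f,g)=S\omega\oplus A\oplus S\omega'$ of $\im(fg)$ by
\[
d\omega=g,\qquad d\omega'=\bar f,\qquad dr=\im(fr)\,\omega-\im(\bar gr)\,\omega'\quad(r\in A).
\]
It is a Koszul factorization on $\re f,\im f$, with generator $\omega$ in degree zero. We tensor it tacitly with a fixed Koszul factorization on $\sum x_i,\sum y_i$, so that it lies in $\cT_4$ when $fg=\alpha_2\alpha_3\alpha_4$. Then
\[K_2=\mathsf K(\alpha_2,\alpha_3\alpha_4),\qquad K_3=\mathsf K(\alpha_3,\alpha_2\alpha_4),\qquad K_4=\mathsf K(\alpha_4,\alpha_2\alpha_3).\]
The generators $v_2v_4+hu_2u_4$ and $u_2v_4+u_4v_2$ of $I(\alpha_2\alpha_4)$ are coprime, so $O$ stabilizes to $\mathsf K(\alpha_2\alpha_4,\alpha_3)$. Exchanging $\omega$ with $\omega'$ and $r$ with $\bar r$ identifies this with $K_3\{2N\}$.

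\begin{definition}
The \emph{vertex} $G\in\cT_4$ is the stabilization of $A/(\alpha_2,\bar\alpha_4)\{2-2N\}$. The \emph{crossing} is the filtered factorization obtained by stabilizing the filtered module $O\{-2N\}$. As an object of $\cT_4$ it is $K_3$. Its complex, in homological degrees $-1,0,1$, is
\begin{equation}\label{sigma}
\sigma=\bigl(K_4\{1\}\longrightarrow G\longrightarrow K_2\{-1\}\bigr).
\end{equation}
\end{definition}

\begin{lemma}\label{symmetry}
Up to isomorphism, $G$ is invariant under the dihedral group of the four ends, and the crossing is invariant under a half turn. Moreover, $G^\vee$ is an even shift of $G$.
\end{lemma}
\begin{proof}
The rotation $z_i\mapsto z_{i+1}$ sends $(u_2,u_3,u_4)$ to $(-u_4,-u_3,u_2)$, acts likewise on the $v_j$, and fixes $h$. Extend it by $\theta\mapsto-\theta$. Then $\alpha_2\mapsto-\bar\alpha_4$ and $\bar\alpha_4\mapsto\alpha_2$. So it preserves $(\alpha_2,\bar\alpha_4)$, and its square preserves the filtered module $O$. The reflection $z_2\leftrightarrow z_4$, extended in the same way, exchanges $\alpha_2$ and $\bar\alpha_4$.

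The object $G$ is a Koszul factorization over $R_4[\theta]/(\theta^2-h)$ on the regular sequence $\sum x_i,\sum y_i,\alpha_2,\bar\alpha_4$. This ring is free over $R_4$, and isomorphic to an even shift of its dual. The four Koszul generators have odd degrees, and $z\mapsto-z$ preserves the ideal of the sequence. The last claim follows.
\end{proof}

Let $\varphi\colon K_2\{2N\}\to K_3$ and $\psi\colon K_3\to K_4\{-2N\}$ be induced by $O^1\subset O$ and $O\to O/O^0$.

\begin{lemma}\label{saddle}
The maps $\varphi$ and $\psi$ generate the $R_4$-modules $\Hom^*(K_2,K_3)$ and $\Hom^*(K_3,K_4)$. Consequently $\Hom^*(K_2,\varphi)$ and $\Hom^*(K_3,\psi)$ are surjective, while $\Hom^*(K_3,\varphi)$ and $\Hom^*(K_4,\psi)$ are injective.
\end{lemma}
\begin{proof}
Use $\mathsf K(\alpha_2\alpha_4,\alpha_3)$ as the middle object. The formulas
\begin{align*}
\varphi&\colon\quad \omega\mapsto\alpha_4\bar\alpha_4\,\omega,\qquad r\mapsto\bar\alpha_4r,\qquad \omega'\mapsto\omega',\\
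\psi&\colon\quad \omega\mapsto\omega,\qquad r\mapsto\alpha_2r,\qquad\omega'\mapsto\alpha_2\bar\alpha_2\,\omega'
\end{align*}
commute with $d$ and lift the two maps of modules. Each has a matrix entry $1$, whereas all entries of $d$ have positive degree. So neither is null-homotopic. By \eqref{homK} both Hom modules are $J\{2N\}$, and a nonzero element of degree $2N$ generates. This gives the surjectivity statements. The other two maps are dual, by (F3), to the surjective maps $\Hom^*(\varphi,K_3)$ and $\Hom^*(\psi,K_4)$.
\end{proof}

Thus $\varphi$ and $\psi$ are the saddle morphisms and $G$ is their convolution. By Lemma~\ref{unique} and \eqref{homK} they determine $\sigma$. So \eqref{sigma} is the complex of \cite{KR07}, up to conventions for gradings and mirror images.

\section{The invariance theorem}\label{sec:main}

We consider tangle diagrams in a disc and closed diagrams on the sphere, and we allow four-valent vertices as well as crossings. A diagram without crossings is a \emph{graph}. Given a diagram $T$, put $G$ at each vertex and the filtered factorization of Section~\ref{sec:crossing} at each crossing, with ends numbered as in the introduction. Glue along the edges, using arcs for strands which meet nothing. Let $C_N(T)$ be the complex of the resulting filtered factorization. It is well defined by Lemma~\ref{symmetry}.

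The terms of $C_N(T)$ are shifted graphs, the \emph{resolutions} of $T$. For a closed graph $\Gamma$ we identify the factorization with its homology $H(\Gamma)$. So for a closed diagram $D$, the complex $C_N(D)$ consists of finite dimensional graded modules over the polynomial ring $R_D$ in the edge variables.

\begin{theorem}[Invariance theorem]\label{invariance}
Up to isomorphism in $K^b(\cT_k)$, the complex $C_N(T)$ is unchanged by the second and third Reidemeister moves. A positive curl shifts it by $\langle1\rangle\{-\nu\}$, and a negative curl by $\langle-1\rangle\{\nu\}$.
\end{theorem}
\begin{proof}
Gluing is an additive functor in each piece. It therefore suffices to treat the local pictures. This is done in Propositions~\ref{R1}, \ref{R2} and \ref{R3} of Section~\ref{sec:moves}, which uses only Sections~\ref{sec:mf} and~\ref{sec:crossing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
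In the split Grothendieck group, $\sigma=G-qK_4-q^{-1}K_2$. A quarter turn takes $\sigma$ to $\bar\sigma$ and fixes $G$. Hence $\sigma-\bar\sigma=(q-q^{-1})(K_2-K_4)$. The other relations in \eqref{skein} follow from Section~\ref{sec:brauer} and Theorem~\ref{invariance}. The link invariant is the cohomology of $C_N(D)\langle-w\rangle\{w\nu\}$.
\end{proof}

We record two consequences for the action of the edge variables.

\begin{corollary}\label{slide}
The elements $x_1+x_3$ and $y_1+y_3$ act by zero on $\sigma$ in $K^b(\cT_4)$.
\end{corollary}
\begin{proof}
By the second move, $\sigma$ is invertible under stacking. So $H^i(\sigma,\sigma)=0$ for $i\neq0$. Now \eqref{ss} gives $H^0(\sigma,\sigma)\cong\End^*(K_3)$ as $R_4$-modules, and $z_1+z_3$ kills the latter.
\end{proof}

Recall that two diagrams of an oriented link, with base points on the same component, are related by Reidemeister moves on the sphere which avoid the base point. The resulting equivalences are linear over the copy of $J$ at the base point.

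\begin{corollary}\label{free}
If $\Gamma$ is a closed graph with $n$ vertices, then $H(\Gamma)\{n\}$ is even. It is free over the algebra $J$ attached to any one edge.
\end{corollary}
\begin{proof}
Use induction on $n$, the case $n=0$ being clear. Replace the vertices by crossings so as to obtain a diagram $D$ of an unlink. Its writhe is congruent to $n$ modulo $2$. Hence $X=C_N(D)\{n\}$ is homotopy equivalent, over $J$, to a complex $X'$ of even free modules. It follows that
\[\bigoplus_iX^{2i}\oplus\bigoplus_iX'^{\,2i+1}\cong\bigoplus_iX^{2i+1}\oplus\bigoplus_iX'^{\,2i}.\]
The module $H(\Gamma)\{n\}$ is a summand of $X^0$. The right hand side is even and free by induction.
\end{proof}

\section{Consequences: BMW algebras and the third grading}\label{sec:consequences}

\subsection{The BMW algebra}
Let $\mathcal S_d\subset\cT_{2d}$ be generated, under sums, summands and grading shifts, by the graphs with $d$ ends at the bottom and $d$ at the top. Stacking makes its split Grothendieck group $K_0(\mathcal S_d)$ a ring. Let $\mathrm{BMW}_d$ be the tangle algebra over $\Z[q^{\pm1}]$ defined by \eqref{skein} with $a=q^\nu$. At $q=1$ it becomes $\mathrm{Br}_d(2N+2)$, with crossings going to negatives of transpositions.

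\begin{corollary}
Taking the class of $C_N(T)$ defines a ring homomorphism $\mathrm{BMW}_d\to K_0(\mathcal S_d)$ onto the span of the classes of graphs. It is injective if $2N+2\geq d$.
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{A} and \eqref{sigma}. The algebra is spanned by descending tangles, one for each Brauer diagram. Pair their images by gluing one to the reflection of another and taking the graded Euler characteristic. At $q=1$, a closed diagram with $n$ crossings and $l$ components has the value $(-1)^n(2N+2)^l$. Up to signs of rows and columns, we obtain the Gram matrix of the tensors in $(\mathbb R^{2N+2})^{\otimes2d}$ attached to the matchings. These are linearly independent if $2N+2\geq d$.
\end{proof}

\subsection{Reduced homology and a uniform bound}
Let $D$ be a diagram, of writhe $w$, of an oriented link $L$ with a distinguished component. Each edge $e$ carries a variable $z_e$, which enters the crossing at its tail as $z_e$ and the one at its head as $-z_e$. By Corollary~\ref{slide}, the variables of two edges on the same component act on $C_N(D)$ by homotopic maps. The homotopies are $R_D$-linear.

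Choose edges $e_1,\dots,e_\ell$, one on each component, with $e_1$ on the distinguished one. Let $\oC_N(D)$ be the Koszul complex of $x_{e_2},\dots,x_{e_\ell}$ on
\[\bigl(C_N(D)/(x_{e_1},y_{e_1})\bigr)\langle-w\rangle\{w\nu+2N\}.\]
Here each Koszul factor is $R_D\{1\}\to R_D\{-1\}$, in homological degrees $-1,0$. Because of the homotopies, the choice of $e_2,\dots,e_\ell$ does not matter. So all marked points can be kept outside any given Reidemeister move. The cohomology $\oH_N(L)$ of $\oC_N(D)$ is therefore an invariant. By Corollary~\ref{free}, its Euler characteristic is
\begin{equation}\label{euler}
(q^{-1}-q)^{\ell-1}F_L(q^\nu,q).
\end{equation}

Call a sequence of graded spaces $(V_N)_{N\geq1}$ \emph{bounded} if there is a constant $c$ such that, for all $N$, we have $\dim V_N\leq c$ and every degree of $V_N$ has the form $i(2N+1)+j$ with $|i|,|j|\leq c$. This property passes to subquotients and extensions. It is preserved by shifts $\{i\nu+j\}$ with fixed $i,j$.

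\begin{prop}\label{bounded}
For every $L$, the sequence $\oH_N(L)$ is bounded.
\end{prop}
\begin{proof}
For an unlink, $\oH_N$ is a tensor power of the Koszul homology of $x$ on $J\{-2N\}$. This is bounded, since the kernel of $x$ is spanned by $x^{2N},y$ and the cokernel by $1,y$.

For a closed diagram $D$ with a chosen edge $e_1$, let $B_N(D)$ be the cohomology of the Koszul complex of \emph{all} the $x_e$ on $C_N(D)/(x_{e_1},y_{e_1})$. Suppose that $D$ represents $L$. After a linear change, the sequence $(x_e)$ consists of $x_{e_2},\dots,x_{e_\ell}$ and of elements with $R_D$-linear null-homotopies. So, up to shift, $B_N(D)$ is the tensor product of $\oH_N(L)$ with an exterior algebra independent of $N$. In particular, one is bounded if and only if the other is.

Filter this Koszul complex by the homological degree of $C_N(D)$. The subquotients are sums over resolutions $\Gamma$. The cohomology of the summand for $\Gamma$ is a shift of $B_N(\Gamma)$, tensored with an exterior algebra for the edges which are merged in $\Gamma$. Thus it suffices to show that $B_N(\Gamma)$ is bounded for every closed graph $\Gamma$.

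We use induction on the number of vertices. Choose an unlink diagram $D$ whose crossings are the vertices of $\Gamma$. Then $B_N(D)$ is bounded. In the filtration just described, $\Gamma$ occurs exactly once, and the contributions of all other resolutions are bounded by induction. The long exact sequences show that $B_N(\Gamma)$ is bounded as well.
\end{proof}

\subsection{Deforming the potential}
Let $\eps$ be a variable of positive even degree. Let $p\in\C[\eps][x]$ be odd in $x$ and homogeneous, with $p\equiv x^\nu$ modulo $\eps$. Let $\xi\in\C[\eps]$ be zero or of degree $2$, with $p'(\xi)=0$. The definitions of $K_m$, $G$ and $\sigma$ apply to $W_\eps=xy^2+p$, since \eqref{pot} only used that $x^\nu$ is odd. Formula \eqref{homK} and the first assertion of Lemma~\ref{saddle} hold with the same proofs, with $J$ replaced by $J_\eps=\C[\eps][x,y]/(xy,y^2+p')$.

Let $H_\eps(\Gamma)$ be the homology of a closed graph for $W_\eps$. By Corollary~\ref{free}, $H(\Gamma)$ lies in one parity. The long exact sequence for multiplication by $\eps$ shows that $\eps$ is surjective on the part of $H_\eps(\Gamma)$ of the other parity. That part is bounded below, so it vanishes. Hence $H_\eps(\Gamma)$ is free over $\C[\eps]$, and reduces to $H(\Gamma)$ at $\eps=0$. Lifting a $J$-basis and comparing ranks shows that it is free over $J_\eps$.

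Define $\oC_\eps(D)$ like $\oC_N(D)$, but with $x_{e_1}-\xi$ in place of $x_{e_1}$. We have shown that it is a bounded complex of graded free $\C[\eps]$-modules of finite rank. Its fibre at $\eps=0$ is $\oC_N(D)$. Its fibre $\oC_{\eps=1}(D)$ is the reduced complex for the inhomogeneous potential $W_1$. In particular
\begin{equation}\label{semicont}
\dim H(\oC_{\eps=1}(D))\leq\dim\oH_N(L).
\end{equation}

The complex for $W_1$ is the direct sum of its localizations at points of $\operatorname{Spec}R_D$. Each summand is computed by completed factorizations, and at each point that occurs all $z_e$ are critical points of $W_1$. Moreover,
\begin{equation}\label{constant}
\text{\emph{a summand is contractible unless $z_e$ is constant along each component.}}
\end{equation}
Indeed, if $z_1+z_3\neq0$ at a crossing, then the completion of $K_3$ vanishes. In \eqref{tri} we get $Y\cong X^1$, and $Y\to X^{-1}[1]$ vanishes since $\Hom^*(K_2,K_4)$ is even. So the completion of $\sigma$ is split exact.

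\begin{prop}\label{compare}
Let $N<N'$ and $\deg\eps=4(N'-N)$. There is a bounded complex of graded free $\C[\eps]$-modules of finite rank with the following properties. Its fibre at $\eps=0$ has cohomology $\oH_{N'}(L)$. Its fibre at $\eps=1$ has cohomology $\oH_N(L)$, with the $q$-grading read modulo $2(N'-N)$.
\end{prop}
\begin{proof}
Apply the construction to $N'$, with $p=x^{2N'+1}+\eps x^{2N+1}$ and $\xi=0$. The fibre at $\eps=1$ is graded modulo $2(N'-N)$. Modulo this number, all degrees and shifts for $N'$ agree with those for $N$.

The only critical point of $W_1$ with $x=0$ is the origin. By \eqref{constant} and the definition of the reduced complex, only the summand where all $z_e=0$ has cohomology. Put
\[s=(1+x^{2(N'-N)})^{1/(2N+1)},\qquad \tilde x=sx,\qquad\tilde y=s^{-1/2}y.\]
Then $W_1=\tilde x\tilde y^2+\tilde x^{2N+1}$. This formal change of coordinates respects the cyclic grading and commutes with $z\mapsto-z$. It therefore respects gluing, and identifies the completed $K_m$ for $W_1$ with those for $W$.

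The two versions of $\varphi$ are homogeneous generators of one cyclic module over a local ring. They differ by a unit of degree zero, which we absorb into an automorphism of $K_2$. The same holds for $\psi$ and $K_4$. By Lemma~\ref{unique}, whose proof applies to completed factorizations, the two crossing complexes are isomorphic. Finally, the ideal $(x_{e_1},y_{e_1})$ is unchanged, and the other $x_{e_i}$ change by units.
\end{proof}

\begin{prop}\label{slN}
If $L$ is a knot and $N\geq2$, then $\dim\oH_N(L)$ is at least the dimension of the reduced $\mathfrak{sl}(N)$ homology of $L$ from \cite{KR08a}.
\end{prop}
\begin{proof}
Take $\deg\eps=2$, $p'=\nu(x^2-\eps^2)^N$ and $\xi=\eps$. By \eqref{constant}, only the point where all $z_e=(1,0)$ contributes to the cohomology of $\oC_{\eps=1}(D)$. In suitable formal coordinates at $(1,0)$ we have $W_1=\text{const}+\tilde x^{N+1}+\tilde y^2$.

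At this point the smoothing of a crossing which does not respect the orientation vanishes. Let $K_{\rm or}$ be the other smoothing. Then $\sigma$ is a two-term complex. It is determined by the triangle on a generator of $\Hom^*(K_{\rm or},K_3)$ or of $\Hom^*(K_3,K_{\rm or})$, according to the sign of the crossing. Both $K_{\rm or}$ and $K_3$ are tensor products of a factor for $\tilde x^{N+1}$ and a factor for $\tilde y^2$. Factorizations of a nondegenerate quadratic form in four variables form the category of $\Z/2$-graded vector spaces. The two factors for $\tilde y^2$ have one-dimensional $\End^*$, so they are isomorphic up to suspension. Thus, up to suspension, $\sigma$ is the analogous two-term complex for $\tilde x^{N+1}$, tensored with the factor of $K_3$ for $\tilde y^2$. The latter factors glue to a circle, with one-dimensional homology.

It remains to recognize the complexes for $\tilde x^{N+1}$. Modulo the linear relation at a crossing, their potential is $fgk$, where $f$ and $g$ are the linear equations of the two matchings. Write $(f\mid gk)$ for the rank one factorization with entries $f$ and $gk$. The crossing complexes of \cite{KR08a} are the natural maps, in the two directions, between $(f\mid gk)$ and the wide edge $(fg\mid k)$. In both cases the third object of the triangle is $(g\mid fk)$, and the connecting map has entries $\pm1$ and $\pm k$. Having a unit entry, it generates the Hom module $\C[\tilde x]/(\tilde x^N)$. So $\oC_{\eps=1}(D)$ computes the reduced $\mathfrak{sl}(N)$ homology of $L$ or of its mirror image. These have the same dimension, and \eqref{semicont} gives the claim.
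\end{proof}

\subsection{The third grading}
\begin{proof}[Proof of Theorem~\ref{B}]
Let $c$ be a constant for the bounded sequence $\oH_N(L)$. If $2N+1>2c$, then each of its $q$-degrees is $i(2N+1)+j$ for a unique pair with $|i|,|j|\leq c$. Recording this pair as $a^iq^j$ gives a triple grading on $\oH_N(L)$. Let $P_N(a,q,t)$ be its Poincar\'e polynomial.

By Proposition~\ref{compare}, $\dim\oH_N(L)$ is weakly increasing in $N$. It is also bounded, so it is constant for $N\geq N_0$, where we may assume $2N_0+1>2c$. For $N'>N\geq N_0$, the two fibres in Proposition~\ref{compare} then have cohomology of the same dimension. Hence the cohomology over $\C[\eps]$ is free, and $\oH_N(L)\cong\oH_{N'}(L)$ with $q$-degrees read modulo $2(N'-N)$. Now
\[i(2N'+1)+j\equiv i(2N+1)+j\pmod{2(N'-N)}.\]
For fixed $N$ and large $N'$, these residues are distinct for distinct pairs with $|i|,|j|\leq c$. Thus $P_N=P_{N'}$ for all large $N'$. It follows that $P_N$ does not depend on $N\geq N_0$.

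Define $\cH(L)$ to be $\oH_N(L)$, with its triple grading, for large $N$. Then 2.) holds. It characterizes $P_L$, so $\cH(L)$ is an invariant. Part 1.) holds because, by \eqref{euler}, it holds at $a=q^{2N+1}$ for infinitely many $N$.

For 3.), fix $N\geq1$ and take $N'$ large. Consider the $\eps$-adic spectral sequence of the complex in Proposition~\ref{compare}. It starts at $\oH_{N'}(L)=\cH(L)$. Its $k$th differential has homological degree $1$ and $q$-degree
\[-4k(N'-N)=-2k(2N'+1)+2k(2N+1).\]
Two $q$-degrees of $\oH_{N'}(L)$ differ by at most $2c(2N'+2)$. So for large $N'$ a nonzero differential has $k\leq2c$, and then it must change $(i,j)$ by $(-2k,\,2k(2N+1))$. The limit agrees with $\oH_N(L)$ modulo $2(N'-N)$. After setting $a=q^{2N+1}$, all degrees lie in a range independent of $N'$. Hence for large $N'$ the gradings agree exactly.

For 4.) we use two results on knots. By \cite[Theorems 1 and 2]{Ras15}, reduced HOMFLY-PT homology has the same dimension as reduced $\mathfrak{sl}(N)$ homology for large $N$, and at least the dimension of reduced Khovanov homology. By \cite{KM11}, the latter has dimension one only for the unknot. Now apply Proposition~\ref{slN}.
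\end{proof}

\section{The Reidemeister relations}\label{sec:moves}

We now supply the local statements used in Theorem~\ref{invariance}. By (F3) and Lemma~\ref{symmetry}, for a graph $Z$ and a diagram $T$ the groups $H^i(Z,C_N(T))$ are, up to an even shift, the cohomology of a closed diagram. It is obtained by drawing the reflection of $Z$ outside the disc containing $T$. We call it the \emph{closure of $T$ by $Z$}.

A corner of a crossing is \emph{positive} if it lies between the ends $1,2$ or $3,4$, and \emph{negative} otherwise. So the resolution in degree $\pm1$ has its two arcs in the corners of sign $\pm$. When the upper strand is vertical, the positive corners are the lower left and the upper right one. The sign of a curl is the sign of the corner which it encloses.

\subsection{The first move}
\begin{prop}\label{R1}
Joining the ends of $\sigma$ at a corner of sign $\pm$ gives the complex $K\langle\pm1\rangle\{\mp\nu\}$. Joining two adjacent ends of $G$ gives $([2N]+[2])K$.
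\end{prop}
\begin{proof}
Join the ends $1$ and $2$ of the crossing. We obtain a filtered factorization with
\[M\cong K,\qquad X^{-1}=K\{1\},\qquad X^1=q^{-1}\delta K.\]
On $\Hom^*(K,-)$, the map $X^1[-1]\to M$ in \eqref{tri} induces $\Hom^*(K_2,\varphi)$. By Lemmas~\ref{saddle} and~\ref{split} it is split surjective. Hence $Y\to X^1$ is split injective with cokernel $M[1]$. So $Y$ is a sum of odd shifts of $K$. As $\End^*(K)$ is even, the map $Y\to X^{-1}[1]$ vanishes. Therefore $X^0\cong X^{-1}\oplus Y$, and $X$ is isomorphic to $M[1]=K\{-\nu\}$ placed in degree $1$. The multiplicity of $K$ in $X^0$ is $q+q^{-1}\delta-q^{-\nu}=[2N]+[2]$.

If we join the ends $1$ and $4$, then $M\to X^{-1}[1]$ induces $\Hom^*(K_4,\psi)$, and so it is split injective. The same argument with all arrows reversed gives $M[-1]$ in degree $-1$.
\end{proof}

\begin{lemma}\label{onecrossing}
The spaces $\Hom^*$ between the objects $K_2$, $K_4$ and $G\{1\}$ are even. For $Z=K_4,G,K_2$, the groups $H^i(Z,\sigma)$ vanish unless $i=-1,0,1$ respectively.
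\end{lemma}
\begin{proof}
By \eqref{homK}, Proposition~\ref{R1} and duality, only the claims on $\End^*(G)$ and $H^i(G,\sigma)$ remain. Apply $\Hom^*(K_3,-)$ to $\varphi$ and $\psi$. By Lemma~\ref{saddle} we get a complex of even spaces
\begin{equation}\label{middle}
J\{4N\}\hookrightarrow J\otimes J\twoheadrightarrow J .
\end{equation}
By the long exact sequences of the filtration, $\Hom^*(K_3,G)$ is its middle homology. So this space and its dual $\Hom^*(G,K_3)$ are even.

Now apply $\Hom^*(G,-)$ to the triangles \eqref{tri} of the crossing. It takes even values on $M=K_3$ and on $X^{\pm1}$. Hence it does so on $Y$, and then on $X^0=G$. All connecting maps vanish by parity. So $\Hom^*(G,-)$ makes the first differential of $\sigma$ injective and the second surjective.
\end{proof}

\subsection{The second move}
Draw $\sigma$ with its positive corners at the top and the bottom. Write $\one=K_4$ and $e=K_2$, and denote stacking by juxtaposition. Then
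\[\sigma=(\one\{1\}\to G\to e\{-1\}),\qquad\bar\sigma=(e\{1\}\to G\to\one\{-1\}).\]

\begin{prop}\label{R2}
We have $\sigma\bar\sigma\cong\one\cong\bar\sigma\sigma$, and $GG\cong[2]G\oplus([2N-1]+1)e$.
\end{prop}
\begin{proof}
Call an object \emph{good} if it is a summand of a sum of even shifts of $\one$, $e$ and $G\{1\}$. By Lemma~\ref{onecrossing}, there is no nonzero morphism from a good object to the suspension of a good object.

The complex $X=\sigma\bar\sigma$ belongs to a filtered factorization $M\cong K_3K_3\cong\one$. Its terms in degrees $-2,\dots,2$ are
\[
e\{2\},\quad (G\oplus Ge)\{1\},\quad \one\oplus GG\oplus\delta e,\quad(G\oplus eG)\{-1\},\quad e\{-2\}.
\]
By Proposition~\ref{R1}, $Ge\cong eG\cong([2N]+[2])e$. So all terms outside degree zero are good. The closure of $X$ by $e$ has a positive and a negative curl, whence $H^{\pm2}(e,X)=0$. By Lemma~\ref{split}, the first differential is split injective and the last one is split surjective.

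Merge the first two steps of the filtration, and also the last two. On the complex, this cancels $X^{\pm2}$ against summands of $X^{\pm1}$. We are now in the situation of \eqref{tri}, with $M$ and $X^{\pm1}$ good. The map $X^1[-1]\to M$ vanishes, so $Y\cong M\oplus X^1$ is good. Then $Y\to X^{-1}[1]$ vanishes too. Both triangles split, and $X\cong M\cong\one$. A half turn gives $\bar\sigma\sigma\cong\one$.

Taking the alternating sum of the five terms above gives the formula for $GG$ in the split Grothendieck group. By the Krull--Schmidt property it holds for the objects.
\end{proof}

\begin{corollary}\label{twist}
Consider the diagram with four ends in which a crossing and a vertex enclose a bigon. If the bigon occupies a positive corner of the crossing, then the first differential of its complex is split injective. If it occupies a negative corner, then the last differential is split surjective.
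\end{corollary}
\begin{proof}
In the first case the complex is $\sigma G$, with first term $G\{1\}$. Up to shift, $H^{-1}(G,\sigma G)=H^{-1}(GG,\sigma)$, since the two closures are the same diagram. This group vanishes by Proposition~\ref{R2} and Lemma~\ref{onecrossing}. Now use Lemma~\ref{split}. In the second case the last term is $G\{-1\}$, and likewise $H^1(G,\bar\sigma G)=H^1(GG,\bar\sigma)=0$.
\end{proof}

\begin{corollary}\label{small}
If $\Gamma$ is a closed graph with $n\leq5$ vertices, then $H(\Gamma)\{n\}$ is even.
\end{corollary}
\begin{proof}
We may assume that $\Gamma$ is connected and $n\geq1$. It has $n+2$ faces with $4n<3(n+2)$ sides in total. Hence it contains a monogon, or a bigon with two distinct vertices. The decompositions in Propositions~\ref{R1} and~\ref{R2} reduce $n$, and their shifts are congruent modulo $2$ to the number of vertices lost.
\end{proof}

\subsection{The key relation: moving a strand past a vertex}
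Let $Z$ be a diagram with four ends. Denote by $X(Z)$ and $X'(Z)$ the complexes of the following diagrams. In them, a vertical strand from $s$ to $n$ passes over the two left legs, respectively the two right legs, of $Z$.
\[
\begin{tikzpicture}[thick,scale=0.85]
\foreach \s/\x/\lab in {0/-0.8/{X(Z)},6/0.8/{X'(Z)}}{
\begin{scope}[xshift=\s cm]
\draw (-1.5,-0.9) node[left]{$l_1$} -- (1.5,0.9) node[right]{$r_2$};
\draw (-1.5,0.9) node[left]{$l_2$} -- (1.5,-0.9) node[right]{$r_1$};
\draw[white,line width=6pt] (\x,-1.1) -- (\x,1.1);
\draw (\x,-1.2) node[below]{$s$} -- (\x,1.2) node[above]{$n$};
\node[circle,draw,fill=white,inner sep=2pt] at (0,0) {$Z$};
\node at (0,-2.1) {$\lab$};
\end{scope}}
\end{tikzpicture}
\]
Let $c_1,c_2$ be the lower and upper crossing on this strand in $X(Z)$, and $c_1',c_2'$ those in $X'(Z)$. Each has its positive corners at the lower left and the upper right.

Both constructions add a disjoint arc to $Z$ and then attach two crossings to the boundary. Attaching a crossing is an autoequivalence of $K^b(\cT_6)$ by Proposition~\ref{R2}. Hence
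\begin{equation}\label{ff}
H^i(X(Z),X(Z'))\cong J\otimes H^i(Z,Z')\cong H^i(X'(Z),X'(Z')).
\end{equation}
If we forget the filtrations, then each crossing becomes $K_3$. So the factorizations underlying $X(Z)$ and $X'(Z)$ are isomorphic. Both are the tensor product of that of $Z$ with the arc from $s$ to $n$.

\begin{prop}\label{key}
We have $X(G)\cong X'(G)$ in $K^b(\cT_6)$.
\end{prop}
\begin{proof}
Write $X=X(G)$ and $X'=X'(G)$, and call the given vertex $v$. We check the hypotheses of Lemma~\ref{rigid}. For the pairs $(X,X)$ and $(X',X')$ they hold by \eqref{ff}. A half turn exchanges $X$ and $X'$. So it suffices to treat $H^i(X,X')$.

\emph{Step 1: $H^{-1}(X,X')$ is even.} A resolution with $k$ vertices occurs in $X$ or $X'$ with a shift congruent to $3-k$ modulo $2$. The only resolution with three vertices lies in homological degree zero. So $\Hom^*(X^j,X'^{\,j-1})$ is computed by closed graphs with at most five vertices. It is even by Corollary~\ref{small}.

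\emph{Step 2: the terms in degrees $\pm2$ cancel.} Replace $c_1$ by its resolution of degree $1$. Then $c_2$ and $v$ enclose a bigon at the lower right corner of $c_2$, which is negative. By Corollary~\ref{twist}, a component of $X^1\to X^2$ is split surjective. Now replace instead $c_2$ by its resolution of degree $-1$. Then $c_1$ and $v$ enclose a bigon at the upper right corner of $c_1$, which is positive. So a component of $X^{-2}\to X^{-1}$ is split injective.

Thus $X$ is isomorphic to a complex in degrees $-1,0,1$, whose last term $Q$ is a summand of $X^1$. By symmetry, $X'$ is also isomorphic to a complex in these degrees. Hence $H^i(X,X')=0$ for $i<-2$, and $H^{-2}(X,X')$ embeds into $H^{-1}(Q,X')$. It remains to show that $H^{-1}(X^1,X')=0$.

\emph{Step 3: the summands of $X^1$.} There are two resolutions in degree $1$. If $c_1$ is smoothed, we get the arc from $s$ to $l_1$ next to a bigon, which decomposes by Proposition~\ref{R2}. If $c_2$ is smoothed, we get a tree. So $X^1$ is a sum of shifts of the following graphs $Z$:
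\begin{enumerate}[(a)]
\item the three arcs $sl_1$, $l_2n$ and $r_1r_2$;
\item the arc $sl_1$, and a vertex $v_2$ with legs $l_2,n,r_2,r_1$;
\item a vertex $v_1$ with legs $s,l_1,l_2$ and a vertex $v_2$ with legs $n,r_2,r_1$, joined by an edge.
\end{enumerate}

\emph{Step 4: the closures.} We show that the closure of $X'$ by each of these graphs has no cohomology in negative degrees.

In case (a), the arc $r_1r_2$ lets us remove $c_1'$ and $c_2'$ by the second Reidemeister move. The result lies in degree zero.

In case (b), the lower left corner of $c_1'$ lies in a bigon with $v$, and the upper right corner of $c_2'$ lies in a bigon with $v_2$. Both corners are positive, and the two vertices are distinct. By Corollary~\ref{twist}, the closure is isomorphic to a gluing of two complexes in degrees $0,1$.

In case (c), the edges $l_1$ and $l_2$ form a bigon between $v$ and $v_1$. Decompose it by Proposition~\ref{R2}. In a summand $e$, the two right legs of $v$ are joined to each other. So the second Reidemeister move removes $c_1'$ and $c_2'$. In a summand $G$, the vertices $v$ and $v_1$ merge. The merged vertex forms a bigon with the lower left corner of $c_1'$, and $v_2$ forms a bigon with the upper right corner of $c_2'$. We conclude as in case (b).
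\end{proof}

\subsection{The third move}
In every third Reidemeister move, the top strand passes over a crossing of the other two. So the following statement covers all cases.

\begin{prop}\label{R3}
If $Z$ is a single crossing, of either kind, then $X(Z)\cong X'(Z)$.
\end{prop}
\begin{proof}
Number the ends of $Z$ so that its complex is $\sigma$. For $Z_0\in\{K_4,G,K_2\}$ we have $X(Z_0)\cong X'(Z_0)$. For $G$ this is Proposition~\ref{key}. For one smoothing the two diagrams coincide, and for the other they differ by two second Reidemeister moves.

Let $X_1,X_2\in\{X,X'\}$. Together with \eqref{ff} we obtain
\[H^i(X_1(Z_0),X_2(\sigma))\cong J\otimes H^i(Z_0,\sigma).\]
By Lemma~\ref{onecrossing}, this is concentrated in $i=-1,0,1$ for $Z_0=K_4,G,K_2$. These are exactly the homological degrees in which the three objects occur in $\sigma$. Filtering $X_1(\sigma)$ by the terms of $\sigma$, we conclude that $H^i(X_1(\sigma),X_2(\sigma))=0$ for $i\neq0$. Now Lemma~\ref{rigid} applies.
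\end{proof}

\section{Example: the Kauffman homology of the trefoil}\label{sec:example}

The braid closure of $\sigma^3$ is the trefoil of writhe $-3$. We compute its reduced homology for all $N$. Shifts are written multiplicatively, with $a=q^\nu$.

By Proposition~\ref{R1} we have $\sigma e\cong ta^{-1}e$. By Proposition~\ref{R2} and Corollary~\ref{twist}, $\sigma G$ is isomorphic to a complex
\[q^{-1}G\oplus([2N-1]+1)e\longrightarrow q^{-1}([2N]+[2])e\]
in degrees $0,1$. Its closure by $e$ has a positive curl, so $H^0(e,\sigma G)=0$. By Lemma~\ref{split} the copies of $e$ in degree zero cancel, and
\[\sigma G\cong\bigl(q^{-1}G\longrightarrow(q^{-2}+a^{-1}q)e\bigr).\]
Resolving one crossing at a time, we find that $\sigma^3$ is an iterated extension of
\[
t^{-2}q^2\sigma,\quad t^{-1}q\,\sigma G,\quad q^{-1}\sigma G,\quad ta^{-1}e,\quad t^2(a^{-1}q^{-2}+a^{-2}q)e,\quad t^3a^{-2}q^{-1}e .
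\]

Now close the braid and reduce at one closing edge. Let $x$ be the variable of the other closing edge. The reduced closures of $\sigma$ and $e$ are one-dimensional, of degrees $t^{-1}a$ and $1$. By Lemma~\ref{onecrossing} and \eqref{ss}, the closure of $\sigma G$ has cohomology only in degree zero. Up to shift it is the middle homology of \eqref{middle}. After reduction this becomes
\[
E=(\operatorname{rad}J/\operatorname{soc}J)\{-2N\}\cong\C[x]/(x^{2N-1})\{2-2N\}\oplus\C .
\]
For degree reasons, the only possible differential between the six pieces is a $\C[x]$-linear map $qE\to q^{-1}E$. Since the trefoil is a knot, $x$ acts by zero on its reduced homology. So the kernel is contained in the kernel of $x$, which has graded dimension $q^{2N-1}+q$. Likewise the cokernel has graded dimension at most $q^{1-2N}+q^{-1}$. Their difference is $(q-q^{-1})\dim_qE$, so both bounds are attained.

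Multiplying by the normalization $t^3a^{-3}$ gives the same expression for every $N$. Hence
\begin{align*}
P_L(a,q,t)={}&a^{-2}(q^2+t^2q^{-2})+a^{-3}(t^2q+t^3q^{-1})\\
&+a^{-4}(t^3q^2+t^4+t^5q^{-2})+a^{-5}(t^5q+t^6q^{-1}).
\end{align*}
After inverting $a$ and $q$, this is the polynomial predicted in \cite{GW05}.

\end{document}
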